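# The Fröhlich polaron at the one-phonon threshold: finitely many bound states and the end-point law at every coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, at every coupling strength, the fiber Hamiltonian of the Fröhlich polaron has only finitely many eigenvalues below its essential spectrum, with a bound independent of the total momentum. Finiteness holds in every dimension and for all even form factors with $v/(1+|k|)\in L^2$. For the three-dimensional Fröhlich model we also prove the predicted end-point law: at the critical momentum the ground state energy meets the continuum quadratically, and the quasiparticle weight vanishes linearly.

## 1. Introduction and results

On the bosonic Fock space $\mathcal F$ over $L^2(\mathbb R^d)$, with vacuum $\Omega$, consider
$$H(P)=\tfrac12(P-P_f)^2+N+\Phi(v),\qquad \Phi(v)=a(v)+a^*(v),\qquad P\in\mathbb R^d .$$
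Here $N$ is the number operator and $P_f=d\Gamma(k)$. We assume throughout that
$$|v(-k)|=|v(k)|,\qquad (1+|k|)^{-1}v\in L^2(\mathbb R^d),\tag{A}$$
and we define $H(P)$ as a form sum. The *Fröhlich model* is the case $d=3$, $v(k)=\sqrt{\alpha/(2\pi^2)}\,|k|^{-1}$, with $\alpha>0$. Put $E(P)=\inf\sigma(H(P))$ and $E_0=E(0)$.

### Previous results

For the Fröhlich model, $\sigma_{\rm ess}(H(P))=[E_0+1,\infty)$ [9, 10]. The following is known about the eigenvalues below $E_0+1$.

* At weak coupling there is at most one. Seiringer [2] proved this for $P=0$. Mitrouskas [3], together with the work of Dahlbæk [4], extended it to all $P$.
* As $\alpha\to\infty$ their number tends to infinity (Mitrouskas and Seiringer [5]). The Bogoliubov Hamiltonian that arises in this limit has infinitely many eigenvalues accumulating at the threshold.
* For every $\alpha$ there are none when $|P|$ is large (Schmidt [6]).

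Outside weak coupling and large momentum, these results leave open whether the number is finite. The general theory of such models allows accumulation at the threshold and countably many mass shells [12, 13].

The Fröhlich energy is radial, and we write it as $E(p)$ with $p=|P|$. By Polzer [7] and Schmidt [6], there is $P_c\in(0,\infty)$ such that $E$ is strictly increasing on $[0,P_c]$ and equals $E_0+1$ on $[P_c,\infty)$. There is no ground state for $p>P_c$ [7]. Pitaevskii's theory of end points [16] predicts that $E$ is parabolic just below $P_c$; see Prokof'ev and Svistunov [17] for the polaron case and for numerical evidence. To my knowledge this had not been proved.

### New results

**Theorem 1.** *Let $d\ge1$ and assume (A). For every $P$,*
$$\mathcal N(P):=\dim\operatorname{Ran}\mathbf 1_{(-\infty,E_0+1]}(H(P))<\infty .$$
*Moreover, $\mathcal N$ is bounded on every set of momenta on which $\nu(P):=\|v\|_{L^2(\{|k-P|<1\})}$ is bounded.*

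The function $\nu$ is bounded for the Fröhlich model, and for its $d$-dimensional versions $v\propto|k|^{-(d-1)/2}$. In the Fröhlich model, eigenvalues cannot accumulate at the threshold from above either.

**Theorem 2.** *For the Fröhlich model and every $\alpha>0$ there are $\kappa_\alpha>0$ and $n_\alpha<\infty$ such that, for every $P$, the operator $H(P)$ has at most $n_\alpha$ eigenvalues in $(-\infty,E_0+1+\kappa_\alpha]$, counted with multiplicity.*

For $p<P_c$, let $Z(p)$ be the squared overlap of the normalized ground state with $\Omega$.

**Theorem 3.** *For the Fröhlich model and every $\alpha>0$ there are $A_\alpha,Z_\alpha\in(0,\infty)$ such that, as $p\uparrow P_c$,*
$$E_0+1-E(p)\sim A_\alpha(P_c-p)^2,\qquad E'(p)\sim 2A_\alpha(P_c-p),\qquad Z(p)\sim Z_\alpha(P_c-p).$$
*There is no ground state at $|P|=P_c$. The function $E$ is $C^1$ on $\mathbb R^3$ but not $C^2$.*

The proofs do not give the dependence of the constants on $\alpha$.

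### Method

The key idea comes from Ibrogimov's work on the spin-boson model with two photons [1], where it is credited to Ikromov and Sharipov. From the kernel of an effective one-boson operator one subtracts its values at the threshold, in each variable. The subtracted part has finite rank, so its size is irrelevant for counting eigenvalues. The remainder vanishes at the threshold and is controlled by the kinetic energy. At weak coupling, the same splitting is used on the bare one-phonon sector in [2, 3].

At arbitrary coupling the bare sector cannot be isolated. We apply the splitting, to higher order, to states consisting of a fully dressed polaron and one extra phonon. Such states appear in scattering theory [13]. Schmidt [6] used them for large $|P|$, where the interaction of the extra phonon is small and the complementary states lie above the threshold. Neither property holds for general $P$. We show that both hold after imposing finitely many linear conditions.

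## 2. Preliminaries

Second quantization of a unimodular multiplier preserves $N$, $P_f$ and $\Omega$. We may therefore assume $v=-|v|$. Inner products are antilinear in the first argument. The form of an operator $X$ is written $X[\varphi,\psi]$, and $X[\varphi]=X[\varphi,\varphi]$.

Let $\pi=P-P_f$ and $T(P)=\frac12\pi^2+N+1$. Let $\mathcal Q$ be the common form domain of the $T(P)$, with norm $\|T(0)^{1/2}\cdot\|$. Put $v_\Lambda=v\mathbf 1_{|k|\le\Lambda}$. The Lieb–Yamazaki identity [14]
$$a(v-v_\Lambda)=\sum_j\big[\pi_j,\,a\big(k_j|k|^{-2}(v-v_\Lambda)\big)\big]$$
gives
$$|\langle\varphi,a(v-v_\Lambda)\psi\rangle|\le 3\,\big\||k|^{-1}(v-v_\Lambda)\big\|\,\|T(P)^{1/2}\varphi\|\,\|T(P)^{1/2}\psi\|.\tag{2.1}$$
Thus $\Phi(v)$ is infinitesimally form bounded by $T(P)$, uniformly in $P$. In particular $E_*:=\inf_PE(P)$ is finite. We will see in Lemma 6 that $E_*=E_0$. Set
$$h(P)=H(P)-E_*\ge0,\qquad e(P)=E(P)-E_*,\qquad L_P=h(P)-1 .$$
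There is $C_0$ such that, for all $P$,
$$C_0^{-1}T(P)\le h(P)+1\le C_0T(P).\tag{2.2}$$
The form $h(P)$ is a quadratic polynomial in $P$ with gradient $\pi$. Hence its resolvent is analytic in $P$ as a map $\mathcal Q^*\to\mathcal Q$. By (2.2),
$$\text{every derivative of }(h(P)+s)^{-1}\text{ in }(P,s)\text{ is bounded on }\mathcal F,\text{ uniformly for }P\in\mathbb R^d,\ s\ge\tfrac12 .\tag{2.3}$$

Let $(\mathcal A\varphi)(k)=a_k\varphi$. Then $\mathcal A^*\mathcal A=N$ and $\mathcal A^*\Xi=\int a_k^*\,\Xi(k)\,dk$, with $\|\mathcal A^*\Xi\|\le\|(N+1)^{1/2}\Xi\|$. Let $\mathcal Q_1=(N+1)^{-1/2}\mathcal Q$, with its natural norm.

**Lemma 4 (pull-through).** *For $\varphi\in\mathcal Q_1$ and compactly supported $\Xi\in L^2(\mathbb R^d;\mathcal Q_1)$,*
$$L_P[\varphi,\mathcal A^*\Xi]=\int h(P-k)[a_k\varphi,\Xi(k)]\,dk+\int v(k)\langle\varphi,\Xi(k)\rangle\,dk.\tag{2.4}$$
*If $h(P)\psi=\lambda\psi$, then $\|\psi\|_{\mathcal Q_1}\le C\|\psi\|$, locally uniformly in $(P,\lambda)$, and*
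$$(h(P-k)+1-\lambda)\,a_k\psi=-v(k)\psi\quad\text{for a.e. }k.\tag{2.5}$$

*Proof.* First let $\Xi(k)=f(k)\zeta$, where $\varphi$ and $\zeta$ have finitely many nonzero components, each of compact support. Then $v$ may be replaced by $v_\Lambda$ for large $\Lambda$, and (2.4) follows from the canonical commutation relations. For bounded $D\subset\mathbb R^d$, the maps $\mathcal A:\mathcal Q_1\to L^2(D;\mathcal Q)$ and $\mathcal A^*:L^2(D;\mathcal Q_1)\to\mathcal Q$ are bounded. So (2.4) extends by density.

Let $\tau(N)=\min(N+1,j)^{1/2}$. Testing the eigenvalue equation with $\tau(N)^2\psi$ gives
$$h(P)[\tau(N)\psi]=\lambda\|\tau(N)\psi\|^2-\operatorname{Re}\big\langle(\tau(N+1)-\tau(N))^2\psi,\,a(v)\psi\big\rangle\le (C+\lambda)\,T(P)[\psi].$$
Letting $j\to\infty$ and using (2.2) gives the bound in $\mathcal Q_1$. Taking $\varphi=\psi$ in (2.4) gives (2.5). ∎

## 3. Localization below the two-phonon threshold

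The next lemma is an operator inequality of HVZ type, uniform in $P$. Its proof uses the momentum discretization of Glimm–Jaffe and Fröhlich; see [19].

**Lemma 5.** *Let $0\le\chi\in C_c((-\infty,2))$ and $\eta>0$. There are operators $0\le K_P\le\|\chi\|_\infty$, with $\sup_P\operatorname{rank}K_P<\infty$ and $K_P=0$ for large $|P|$, such that for all $P$ and all $\varphi\in\mathcal Q$,*
$$\langle\varphi,\chi(h(P))\varphi\rangle\le K_P[\varphi]+\int\big\langle a_k\varphi,\chi(h(P-k)+1)\,a_k\varphi\big\rangle\,dk+\eta\,(N+1)[\varphi].\tag{3.1}$$

*Proof. Step 1: approximation.* Let $H_\Lambda$ be $H$ with $v$ replaced by $v_\Lambda$. By (2.1) and (2.2),
$$\pm(H(P)-H_\Lambda(P))\le o(1)\,(h(P)+1)\qquad(\Lambda\to\infty),$$
uniformly in $P$. So the resolvents converge in norm, uniformly in $P$, and $H_\Lambda(P)\ge E_*-o(1)$.

Fix $\Lambda$. Tile $\mathbb R^d$ by cubes of diameter $\ell\le1$, and let $\bar k$ be the center of the cube containing $k$. Put
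$$\bar\pi=P-d\Gamma(\bar k),\qquad \bar H(P)=\tfrac12\bar\pi^2+N+\Phi(v_\Lambda),\qquad \bar h(P)=\bar H(P)-E_* .$$
Both $H_\Lambda(P)$ and $\bar H(P)$ are bounded below by $-\|v_\Lambda\|^2$. Let $R$ and $\bar R$ be their resolvents at $-\|v_\Lambda\|^2-1$. Since $\Phi(v_\Lambda)$ is infinitesimally $N$-bounded, the operators $|\pi|R$, $NR$, $|\bar\pi|\bar R$ and $N\bar R$ are bounded uniformly in $P$ and $\ell$. The pointwise bound $|\pi^2-\bar\pi^2|\le\ell N(|\pi|+|\bar\pi|)$ then gives $\|R-\bar R\|\le C_\Lambda\ell$.

Choose first $\Lambda$ large and then $\ell$ small. By the Stone–Weierstrass theorem and (2.3), we can arrange that for all $P$ and $k$,
$$\|\chi(\bar h(P))-\chi(h(P))\|\le\eta,\qquad \|\chi(\bar h(P-\bar k)+1)-\chi(h(P-k)+1)\|\le\eta,\tag{3.2}$$
and that $\inf_P\inf\sigma(\bar h(P))+2>\sup\operatorname{supp}\chi$.

*Step 2: the discretized model.* Let $\mathfrak h_0$ be the span of the restrictions of $v_\Lambda$ to the cubes. It is finite-dimensional, contains $v_\Lambda$, and reduces multiplication by $\bar k$. Hence $\bar h(P)$ is reduced by each summand of
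$$\mathcal F\cong\bigoplus_{j\ge0}(\mathfrak h_0^\perp)^{\otimes_s j}\otimes\mathcal F(\mathfrak h_0).$$
On the $j$-th summand it acts as $j+\bar h(P-\bar k_1-\dots-\bar k_j)|_{\mathcal F(\mathfrak h_0)}$. By Step 1, $\chi(\bar h(P))$ vanishes on the summands with $j\ge2$.

Let $K_P$ be the part of $\chi(\bar h(P))$ on the summand $j=0$. On this summand,
$$\bar H(P)\ge\tfrac12\bar\pi^2+\tfrac12N-2\|v_\Lambda\|^2,\qquad |\bar\pi|\ge|P|-(\Lambda+1)N .$$
Since $N$ has compact resolvent on $\mathcal F(\mathfrak h_0)$, the rank of $K_P$ is bounded uniformly in $P$. The two inequalities also show that $K_P=0$ for large $|P|$.

The component of $\varphi$ with $j=1$ is $\Pi\mathcal A\varphi$, where $\Pi$ is the orthogonal projection of $L^2(\mathbb R^d)\otimes\mathcal F$ onto $\mathfrak h_0^\perp\otimes\mathcal F(\mathfrak h_0)$. The operator $\chi(\bar h(P-\bar k)+1)$ on $L^2(\mathbb R^d)\otimes\mathcal F$ is nonnegative and commutes with $\Pi$. Therefore
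$$\langle\varphi,\chi(\bar h(P))\varphi\rangle\le K_P[\varphi]+\int\langle a_k\varphi,\chi(\bar h(P-\bar k)+1)\,a_k\varphi\rangle\,dk .$$
Now apply (3.2). ∎

The next lemma is known for the Fröhlich model [7, 10]. We prove it under (A), using the periodization idea of Gerlach and Löwen, as in [10].

**Lemma 6.** *We have $E_*=E_0$, and $0$ is a simple isolated eigenvalue of $h(0)$. For every $\delta>0$, $\inf_{|q|\ge\delta}e(q)>0$.*

*Proof.* Let $0<s<1$. Apply Lemma 5 with $\chi=1$ on $[0,s]$, $\operatorname{supp}\chi\subset(-\infty,1)$ and $\eta=1/(4C_0)$. The integral in (3.1) vanishes, so $\frac12\|\varphi\|^2\le K_P[\varphi]$ on $\operatorname{Ran}\mathbf 1_{[0,s]}(h(P))$. Thus the spectrum of $h(P)$ below $1$ is discrete, and $\liminf_{|P|\to\infty}e(P)\ge1$. The function $e$ is continuous by (2.3). It remains to prove that $\ker h(0)$ is one-dimensional and that $\ker h(P)=\{0\}$ for $P\neq0$.

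Fix $P\ne0$. Use the Schrödinger representation $\mathcal F\cong L^2(M,\mu)$ associated with the real subspace $\{f:f(-k)=\overline{f(k)}\}$. In this representation $\Phi(v_\Lambda)$ is multiplication by a real function, and $e^{-tN}$ and $e^{ix\cdot P_f}$ preserve positivity. On $L^2(S^1\times M)\cong\bigoplus_{n\in\mathbb Z}\mathcal F$, set
$$\mathbf H=\bigoplus_n H(nP),\qquad \mathbf H_0=\bigoplus_n\,(T(nP)-1).$$
The operator $e^{-t\mathbf H_0}$ is a Gaussian average over $x$ of the operators $\bigoplus_n e^{ix\cdot(nP-P_f)}e^{-tN}$, so it preserves positivity. The unique ground state of $\mathbf H_0$ is the constant function $1$. By [15, Thm. XIII.43], $\{e^{-\mathbf H_0}\}\cup L^\infty$ acts irreducibly.

By [15, Thm. XIII.45], positivity preservation and irreducibility pass to $\mathbf H$ under the following condition: there are bounded multiplication operators $U_j$ such that $\mathbf H_0+U_j\to\mathbf H$ and $\mathbf H-U_j\to\mathbf H_0$ in the strong resolvent sense, with uniform lower bounds. Take $U_j=\Phi(v_j)\mathbf 1(|\Phi(v_j)|\le b_j)$. Then
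$$|\Phi(v_j)-U_j|\le\Phi(v_j)^2/b_j\le4\|v_j\|^2(N+1)/b_j .$$
If $b_j$ grows fast enough, (2.1) gives $\pm(\Phi(v)-U_j)\le o(1)(\mathbf H_0+1)$, which implies the condition.

For bounded $g$, positivity preservation gives
$$\langle g,e^{-t\mathbf H}g\rangle\le\|g\|_\infty^2\langle1,e^{-t\mathbf H}1\rangle\le\|g\|_\infty^2\,e^{-tE_0}.$$
Hence $\mathbf H\ge E_0$, so $E(P)\ge E_0$. Since $P$ was arbitrary, $E_*=E_0$. By discreteness, $E_0$ is an eigenvalue of $H(0)$. By [15, Thm. XIII.43] it is a simple eigenvalue of $\mathbf H$. Both remaining claims follow. ∎

## 4. The dressed one-phonon channel

Write $B_\delta=\{|q|<\delta\}$. By Lemma 6 and analytic perturbation theory, there are $r\in(0,1]$ and $g_0>0$ such that, on a neighborhood of $\overline{B_r}$:

* $e(q)\le\frac12$ is a simple eigenvalue of $h(q)$, and the rest of the spectrum lies in $[g_0,\infty)$;
* $e(q)$ and a normalized eigenvector $\psi_q\in\mathcal Q$ are real analytic in $q$.

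The analytic function $e\geq 0$ vanishes only at $0$. Łojasiewicz's inequality [18] gives $c>0$ and an integer $m\ge1$ with
$$e(q)\ge c|q|^{2m}\qquad(|q|\le r).\tag{4.1}$$
For the Fröhlich model one can take $m=1$, because $e(q)=|q|^2/(2m_{\rm eff})+O(|q|^4)$ with $1<m_{\rm eff}<\infty$ [7].

Let $0<\delta\le r$. In Sections 4 and 5, the constants $C$ are independent of $P$ and $\delta$. Put $v_P(q)=v(P-q)$. For $f\in L^2(B_\delta)$ define
$$J_Pf=\int f(q)\,a^*_{P-q}\psi_q\,dq,\qquad V_Pf=\int v_P(q)f(q)\,\psi_q\,dq .$$
The map $J_P:L^2(B_\delta)\to\mathcal F$ is bounded, and $(J_P^*\varphi)(q)=\langle\psi_q,a_{P-q}\varphi\rangle$ for $\varphi\in\mathcal Q$.

Apply (2.4) with $\Xi(k)=f(P-k)\psi_{P-k}$. Since $\mathcal Q_1$ is dense in $\mathcal Q$, we obtain $J_Pf\in D(L_P)$ and
$$L_PJ_Pf=J_P(ef)+V_Pf.\tag{4.2}$$
If $L_P\varphi=\kappa\varphi$, then (2.5) gives
$$(e(q)-\kappa)\,(J_P^*\varphi)(q)=-v_P(q)\langle\psi_q,\varphi\rangle .\tag{4.3}$$

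Applying (2.5) to $\psi_q$ itself gives
$$a_{P-q'}\psi_q=-v_P(q')\rho_P(q,q'),\qquad \rho_P(q,q'):=\big(h(q+q'-P)+1-e(q)\big)^{-1}\psi_q .$$
Define
$$G_P(q,q')=\langle\rho_P(q,q'),\rho_P(q',q)\rangle,\qquad W_P(q,q')=-\langle\psi_q,\rho_P(q',q)\rangle .$$
By (2.3), these kernels and all their derivatives in $(P,q,q')$ are bounded on $\mathbb R^d\times B_r\times B_r$. The commutation relations give
$$J_P^*J_P=1+\Gamma_P,\qquad (J_P^*\psi_{q'})(q)=v_P(q)W_P(q,q'),\tag{4.4}$$
where $\Gamma_P$ has the kernel $v_P(q)G_P(q,q')v_P(q')$. Put $M_P(q,q')=G_P(q,q')e(q')+W_P(q,q')$. Then (4.2) and (4.4) yield
$$L_P[J_Pf]=\int e|f|^2\,dq+\iint\overline{(v_Pf)(q)}\,M_P(q,q')\,(v_Pf)(q')\,dq\,dq'.\tag{4.5}$$

**Lemma 7.** *There is $c_1>0$ with the following property. For $0<\delta\le r$ put $\gamma=c_1\delta^{2m}$. Then $\gamma\le\frac12$, $e(q)\ge\gamma$ for $|q|\ge\delta$, and*
$$L_P[\xi]\ge\frac\gamma2\|\xi\|^2-\gamma\|J_P^*\xi\|^2_{L^2(B_\delta)}-K_P[\xi]\qquad(\xi\in\mathcal Q).\tag{4.6}$$
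*Here $K_P\ge0$ depends on $\delta$, and its rank and norm are bounded uniformly in $P$.*

*Proof.* By (4.1) and Lemma 6, we can choose $c_1$ so that $\gamma\le\min(g_0,\frac12)$ and $e(q)\ge\gamma$ for $|q|\ge\delta$. Apply Lemma 5 with $\eta=\gamma/(8C_0)$ and with $\chi(x)=(1+\gamma-x)_+$ for $x\ge0$. We have
$$L_P\ge\gamma-\chi(h(P)),\qquad \chi(h(q)+1)\le\gamma\,\mathbf 1_{|q|<\delta}\,|\psi_q\rangle\langle\psi_q|,\qquad \eta(N+1)\le\tfrac\gamma8(L_P+2).$$
Hence $(1+\frac\gamma8)L_P\ge\frac34\gamma-\gamma J_PJ_P^*-K_P$. This implies (4.6). ∎

## 5. Counting eigenvalues

### Proof of Theorem 1

Fix $\nu_0\ge1$, and let $P$ satisfy $\nu(P)\le\nu_0$. Constants may now depend on $\nu_0$. Set $n=2m+1$. For $\varphi\in\mathcal Q$ define
$$f=J_P^*\varphi\in L^2(B_\delta),\qquad \xi=\varphi-J_Pf\in\mathcal Q .$$
Impose the conditions
$$\int q^\beta\, v_P(q)f(q)\,dq=0\quad\text{for all multi-indices with }|\beta|<n,\qquad K_P\xi=0.\tag{5.1}$$
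They are linear in $\varphi$ and define a subspace of $\mathcal Q$ of codimension at most $\binom{d+2m}{d}+\operatorname{rank}K_P$. We show that, for small $\delta$, $L_P[\varphi]>0$ for every nonzero $\varphi$ in this subspace.

Put
$$X^2=\int e|f|^2\,dq,\qquad Y=\int|q|^n\,|v_Pf|\,dq .$$
By (4.1) and the Cauchy–Schwarz inequality,
$$Y\le C\delta^{m+1}X.\tag{5.2}$$

Let $\mathcal T$ and $\mathcal T'$ take the Taylor polynomial of degree $n-1$ at $0$ in $q$ and in $q'$, respectively. Split
$$M_P=(\mathcal T+\mathcal T'-\mathcal T\mathcal T')M_P+(1-\mathcal T)(1-\mathcal T')M_P .$$
For $n=1$ this is the splitting of [1]. By (5.1), the first part contributes nothing to (4.5). By Taylor's formula in each variable, the second part is bounded by $C|q|^n|q'|^n$. Therefore
$$L_P[J_Pf]\ge X^2-CY^2.\tag{5.3}$$

In the same way, (5.1) allows us to subtract the Taylor polynomial of $\psi_q$ in $V_Pf$, and that of $G_P(q,\cdot)$ in $\Gamma_Pf$. Since $J_P^*\xi=-\Gamma_Pf$ by (4.4), we obtain
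$$\|V_Pf\|\le CY,\qquad\|J_P^*\xi\|\le CY .$$
Inserting these bounds into (4.2) and (4.6) gives
$$|L_P[\xi,J_Pf]|\le|\langle J_P^*\xi,ef\rangle|+|\langle\xi,V_Pf\rangle|\le CXY+CY\|\xi\|,\tag{5.4}$$
$$L_P[\xi]\ge\frac\gamma2\|\xi\|^2-CY^2.\tag{5.5}$$

Combine (5.3)–(5.5), and use $2CY\|\xi\|\le\frac\gamma4\|\xi\|^2+4C^2\gamma^{-1}Y^2$. By (5.2) and $\gamma=c_1\delta^{2m}$,
$$L_P[\varphi]\ \ge\ X^2-CXY-C\gamma^{-1}Y^2+\frac\gamma4\|\xi\|^2\ \ge\ (1-C\delta^2)X^2+\frac\gamma4\|\xi\|^2 .$$
Fix $\delta$ with $C\delta^2\le\frac12$. This choice does not depend on $P$. If $L_P[\varphi]\le0$, then $\xi=0$ and $X=0$. Since $e>0$ almost everywhere, $f=0$, and so $\varphi=0$.

Thus $\operatorname{Ran}\mathbf 1_{(-\infty,0]}(L_P)$ meets the subspace (5.1) only in $0$. Hence
$$\mathcal N(P)\le\binom{d+2m}{d}+\sup_{P'}\operatorname{rank}K_{P'}<\infty.\qquad∎$$

### Proof of Theorem 2

Theorem 1 bounds the number of nonpositive eigenvalues of $L_P$ uniformly in $P$. It remains to count the small positive ones.

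The function $e$ is radial and analytic near $0$, with nondegenerate Hessian. Take $r$ so small that $|e(q)-e(q')|$ is comparable to $\big||q|^2-|q'|^2\big|$ on $B_r$. Apply Lemma 7 with $\delta=r$, and put $\kappa_\alpha=\gamma/4$.

Suppose that $L_P\varphi=\kappa\varphi$, with $\|\varphi\|=1$ and $0<\kappa\le\gamma/4$. Then $e=\kappa$ on a sphere $|q|=s$ with $0<s<r$. Let $u(q)=\langle\psi_q,\varphi\rangle$. Since $J_P^*\varphi\in L^2$ and $\inf_{B_r}|v_P|>0$, equation (4.3) forces the smooth function $u$ to vanish on this sphere.

On each line through the origin, $u$ therefore vanishes at the two points $\pm s$. The error bound for linear interpolation gives $|u(q)|\le C\|u\|_{C^2(B_r)}\big||q|^2-s^2\big|$. By (4.3), the boundedness of $\nu$ and the Sobolev embedding,
$$\|J_P^*\varphi\|\le C\|u\|_{H^4(B_r)} .$$
So (4.6) yields
$$\gamma/4\le C\|u\|^2_{H^4(B_r)}+K_P[\varphi].$$
Sum this inequality over an orthonormal family of $j$ such eigenvectors. Bessel's inequality gives
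$$j\gamma/4\le C\sum_{|\beta|\le4}\int_{B_r}\|\partial^\beta\psi_q\|^2\,dq+\operatorname{tr}K_P .$$
The right side is bounded uniformly in $P$. ∎

## 6. The end point: proof of Theorem 3

We now consider the Fröhlich model, still with the sign convention $v<0$. Besides the facts about $P_c$ and $m_{\rm eff}$ quoted above, we use two known results.

**(a)** If $H(P)$ has a ground state, it is unique up to a constant and can be chosen with all Fock components strictly positive almost everywhere (Miyao [11]; see also [7, Sec. 1]). We choose $\psi_q$ in this way.

**(b)** Let $0<p<P_c$ and $p'>p$. Put $t=(p'^2-p^2)/2$, and let $\Delta>0$ be the spectral gap above $E(p)$. Polzer [8, Thm. 1] proved that
$$E(p')-E(p)\ge\tfrac12(\Delta+t)-\sqrt{\tfrac14(\Delta+t)^2-\Delta Z(p)\,t}.$$
Dividing by $p'-p$ and letting $p'\downarrow p$ gives
$$E'(p)\ge p\,Z(p).\tag{6.1}$$

Fix a unit vector $\omega$. Write $P=p\omega$ with $p\in I=[P_c/2,P_c]$, and put $P_*=P_c\omega$ and $L_*=L_{P_*}$. Take $r<P_c/4$. Then $v_P(q)$ is smooth and bounded away from zero on $I\times\overline{B_r}$. Let $J_P$ act on $L^2(B_r)$. Put $\varepsilon(p)=E_0+1-E(p)$, which decreases to $0$ as $p\uparrow P_c$.

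**Step 1: $\ker L_*=\{0\}$.** This is the positivity argument used in [9] for models with a cutoff. Suppose $\varphi$ is a positive ground state at $P_*$. Then $\langle\psi_0,\varphi\rangle>0$, so (4.3) gives $|(J_{P_*}^*\varphi)(q)|\ge c|q|^{-2}$ near $0$. This contradicts $J_{P_*}^*\varphi\in L^2(B_r)$.

**Step 2: a compactness criterion.** *Let $p_j\uparrow P_c$, and let $\zeta_j$ be bounded in $\mathcal Q$. Suppose that $(L_{P_j}+\varepsilon(p_j))\zeta_j\to y$ in $\mathcal F$ and that the sequence $J_{P_j}^*\zeta_j$ is precompact in $L^2(B_r)$. Then a subsequence of $\zeta_j$ converges in $\mathcal Q$ to a solution of $L_*\zeta=y$.*

To prove this, apply Lemma 7 at $P_*$ with $\delta=r/2$. Together with (2.2), it gives
$$\|\zeta\|_{\mathcal Q}^2\le C\big(|L_*[\zeta]|+\|J_{P_*}^*\zeta\|_{L^2(B_{r/2})}^2+K_{P_*}[\zeta]\big).\tag{6.2}$$
Since $L_{P_j}+\varepsilon(p_j)\to L_*$ in norm as maps $\mathcal Q\to\mathcal Q^*$, we have $L_*\zeta_j\to y$ in $\mathcal Q^*$. With $t_j=P_j-P_*$,
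$$(J_{P_*}^*\zeta_j)(q)-(J_{P_j}^*\zeta_j)(q+t_j)=\langle\psi_q-\psi_{q+t_j},\,a_{P_*-q}\zeta_j\rangle .$$
The right side is $O(|t_j|)$ in $L^2(B_{r/2})$. Hence, along a subsequence, $J_{P_*}^*\zeta_j$ converges in $L^2(B_{r/2})$. Since $K_{P_*}$ has finite rank, we may assume that $K_{P_*}\zeta_j$ converges too. Applying (6.2) to $\zeta_j-\zeta_l$ proves the criterion.

**Step 3: the singular part.** Choose $\theta\in C_c^\infty(B_r)$ with $0\le\theta\le1$ and $\theta=1$ near $0$. For $\varepsilon\in[0,1]$ let $s_\varepsilon=\theta/(e+\varepsilon)$. The map $\varepsilon\mapsto s_\varepsilon$ is continuous into $L^1$ on $[0,1]$, but $s_0\notin L^2$. By scaling,
$$\sqrt\varepsilon\,\|s_\varepsilon\|_2^2\to b:=\int_{\mathbb R^3}\frac{dq}{(1+|q|^2/(2m_{\rm eff}))^2}\in(0,\infty)\qquad(\varepsilon\downarrow0).\tag{6.3}$$

For $\varepsilon>0$ let $S(p,\varepsilon)=J_Ps_\varepsilon$. By (4.2) and (4.4),
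$$w(p,\varepsilon):=(L_P+\varepsilon)S=J_P\theta+\int v_P(q)s_\varepsilon(q)\,\psi_q\,dq,$$
$$F(p,\varepsilon):=\langle S,w\rangle=\int s_\varepsilon\theta\,dq+\iint (v_Ps_\varepsilon)(q)\big[G_P(q,q')\theta(q')+W_P(q,q')s_\varepsilon(q')\big]v_P(q')\,dq\,dq' .$$
For $f\in C_c^\infty(B_r)$, the vector $J_Pf=\mathcal A^*\big(f(P-\cdot)\,\psi_{P-\cdot}\big)$ is smooth in $P$ with values in $\mathcal F$. In the formulas for $w$ and $F$, the function $s_\varepsilon$ is integrated only against smooth functions. Consequently
$$w,\ \partial_pw,\ F,\ \partial_pF\quad\text{extend continuously to }I\times[0,1].\tag{6.4}$$
For fixed $\varepsilon>0$, the identity $S=(L_P+2)^{-1}(w+(2-\varepsilon)S)$ shows that $S$ is $C^1$ in $p$ with values in $\mathcal Q$.

**Step 4: the regular part converges.** For $p<P_c$, let $\Psi_p$ be the positive ground state normalized by
$$-v(P)\langle\psi_0,\Psi_p\rangle=1.$$
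With $\varepsilon=\varepsilon(p)$, put $\xi_p=\Psi_p-S(p,\varepsilon)$. Then
$$(L_P+\varepsilon)\xi_p=-w(p,\varepsilon).\tag{6.5}$$
Let $u_p(q)=-v_P(q)\langle\psi_q,\Psi_p\rangle$. By (4.3) and (4.4),
$$J_P^*\xi_p=\frac{u_p-\theta}{e+\varepsilon}-\Gamma_Ps_\varepsilon .$$

Since $\|s_\varepsilon\|_1\le C$, (4.4) shows that $q\mapsto\langle\psi_q,S\rangle$ and $\Gamma_Ps_\varepsilon$ are bounded in $C^1(\overline{B_r})$. Hence $\|u_p\|_{C^1}\le C(1+\|\xi_p\|)$. Our normalization gives $u_p(0)=\theta(0)=1$, so the threshold value has again been subtracted. It follows that the functions
$$J_P^*\xi_p\,/\,(1+\|\xi_p\|_{\mathcal Q})$$
are bounded by $C/|q|\in L^2(B_r)$ and are equicontinuous away from $0$. They therefore form a precompact set in $L^2(B_r)$.

Suppose that $\|\xi_{p_j}\|_{\mathcal Q}\to\infty$ for some sequence $p_j\uparrow P_c$. Apply Step 2 to $\xi_{p_j}/\|\xi_{p_j}\|_{\mathcal Q}$, with $y=0$. This produces a nonzero element of $\ker L_*$, contradicting Step 1.

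So $\xi_p$ stays bounded in $\mathcal Q$ as $p\uparrow P_c$. By Step 2 and (6.5), every sequence $p_j\uparrow P_c$ has a subsequence along which $\xi_{p_j}$ converges to a solution of $L_*\xi=-w(P_c,0)$. By Step 1 this solution is unique. Calling it $\xi_*$, we conclude that
$$\xi_p\to\xi_*\quad\text{in }\mathcal Q\qquad(p\uparrow P_c).\tag{6.6}$$

**Step 5: the quasiparticle weight.** By (4.4), $\|S\|^2=\|s_\varepsilon\|_2^2+O(1)$. Together with (6.3) and (6.6), this gives
$$\sqrt{\varepsilon(p)}\,\|\Psi_p\|^2\to b.\tag{6.7}$$
Since $S\perp\Omega$, we have $\langle\Omega,\Psi_p\rangle\to z:=\langle\Omega,\xi_*\rangle\ge0$.

We claim that $z>0$. Testing the eigenvalue equation with $\Omega$ gives
$$\big(\tfrac12p^2-E(p)\big)\langle\Omega,\Psi_p\rangle=\int|v(k)|\,\Psi_p^{(1)}(k)\,dk,\tag{6.8}$$
where the one-phonon component is
$$\Psi_p^{(1)}(k)=s_\varepsilon(P-k)\langle\Omega,\psi_{P-k}\rangle+\xi_p^{(1)}(k)\ge0 .$$
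As $p\uparrow P_c$, this function converges in $L^1_{\rm loc}$ to
$$s_0(P_*-k)\langle\Omega,\psi_{P_*-k}\rangle+\xi_*^{(1)}(k).$$
The limit is nonnegative. It is not the zero function, because the second term is in $L^2$ and the first is not. So the right side of (6.8) has a positive lower limit, and $z>0$. By (6.7),
$$Z(p)\sim\frac{z^2}{b}\sqrt{\varepsilon(p)}.\tag{6.9}$$

**Step 6: the slope.** Fix $p_0\in(P_c/2,P_c)$, and freeze $\varepsilon=\varepsilon(p_0)$ and $\xi=\xi_{p_0}$. For all $p\in I$,
$$(L_P+\varepsilon)[S(p,\varepsilon)+\xi]=F(p,\varepsilon)+2\operatorname{Re}\langle\xi,w(p,\varepsilon)\rangle+(L_P+\varepsilon)[\xi].$$
Differentiate in $p$ at $p_0$. On the left, the terms containing $\partial_pS$ vanish, because $(L_{p_0\omega}+\varepsilon)\Psi_{p_0}=0$. What remains is $\langle\Psi_{p_0},(p_0-\omega\cdot P_f)\Psi_{p_0}\rangle$. By the Hellmann–Feynman formula, this equals $E'(p_0)\|\Psi_{p_0}\|^2$. Writing $p$ for $p_0$ again, we obtain
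$$E'(p)\|\Psi_p\|^2=\partial_pF(p,\varepsilon(p))+2\operatorname{Re}\langle\xi_p,\partial_pw(p,\varepsilon(p))\rangle+\langle\xi_p,(p-\omega\cdot P_f)\xi_p\rangle ,$$
where $\partial_p$ acts on the first argument only.

By (6.4) and (6.6), the right side has a finite limit $D$ as $p\uparrow P_c$. By (6.1), $D\ge P_cz^2>0$. Using (6.7),
$$-\frac{d}{dp}\sqrt{\varepsilon(p)}=\frac{E'(p)}{2\sqrt{\varepsilon(p)}}\longrightarrow\frac D{2b}.$$
Since $\varepsilon(P_c)=0$, integration gives $\sqrt{\varepsilon(p)}\sim\frac D{2b}(P_c-p)$. Together with (6.9), this proves the three asymptotic formulas, with
$$A_\alpha=\frac{D^2}{4b^2},\qquad Z_\alpha=\frac{z^2D}{2b^2}.$$

Finally, $E$ is analytic for $|P|<P_c$ and constant for $|P|\ge P_c$. The asymptotic formula for $E'$ therefore shows that $E$ is $C^1$ but not $C^2$. The absence of a ground state at $|P|=P_c$ is Step 1. ∎
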